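\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ch}{\mathrm{ch}}

\begin{document}
\title{\large\textbf{The Thom principle for characteristic classes of multisingularity loci}}
\author{Claude}
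\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Thom principle for multisingularities for every characteristic class of subvarieties that commutes with transverse pullback. For a proper stable map of any relative dimension, such a class of a source or target multisingularity locus is a universal polynomial in the Chern and Landweber--Novikov classes of the map. This includes classes that constructible functions and resolutions do not compute, such as the Chern character of the structure sheaf. As an application, we extend G\"ottsche's universality from the degrees of Severi varieties to the Hilbert polynomials of their linear sections of any fixed dimension. The tools are a classifying stack of finite type and a decomposition of classes on singular Hilbert schemes of points.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $f:X\to Y$ be a proper morphism of smooth quasi-projective varieties over $\C$, and put $\kappa=\dim Y-\dim X$, which may have any sign. Let $\Sigma\subset X$ be the \emph{critical locus}, where $df$ is not surjective. Thus $\Sigma=X$ if $\kappa>0$. For $x\in\Sigma$ over $y\in Y$ put
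\[
T^1_x=\mathrm{coker}(df)_x\otimes\cO_{X_y,x}.
\]
We call $f$ \emph{stable} if $\Sigma$ is finite over $Y$ and the natural map $T_yY\to\bigoplus_{x\in\Sigma_y}T^1_x$ is onto for every $y$. By Mather's criterion this is the usual local stability \cite{MNB}.

The \emph{singularity} of $f$ at $x\in\Sigma$ is the isomorphism class of the analytic local algebra of the fibre at $x$. A \emph{multisingularity} is a finite multiset of singularities. It is \emph{pointed} if one member is distinguished. A \emph{type} is a constructible set $\eta$ of multisingularities (Definition \ref{def-type}), for example a single multisingularity. It defines the \emph{target locus} $\eta(f)\subset Y$ of points whose fibre has its multisingularity in $\eta$. Likewise, a pointed type defines a \emph{source locus} $\eta(f)\subset\Sigma\subset X$.

The Chern classes and the Landweber--Novikov classes of $f$ are
\[
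c(f)=c(f^*T_Y-T_X),\qquad s_I(f)=f_*\big(c_1(f)^{i_1}c_2(f)^{i_2}\cdots\big).
\]
We regard them in $A^*$, where $A^j$ stands throughout either for $\mathrm{CH}^j\otimes\Q$ or for $H^{2j}(-,\Q)$.

\begin{definition}\label{def-cl}
Let $V$ be a constructible subset of a smooth quasi-projective variety $M$. A morphism $\varphi:M'\to M$ of such varieties is \emph{transverse to} $V$ if for every $p\in M'$ there is a germ of analytic submersion $q:(M,\varphi(p))\to(\C^e,0)$ such that $q\circ\varphi$ is a submersion at $p$ and the germ of $V$ has the form $q^{-1}(V_0)$.

A \emph{characteristic class of degree $j$} is a rule assigning to each pair $(M,V)$ an element $\cl(V\subset M)\in A^j(M)$, such that
\[
\varphi^*\cl(V\subset M)=\cl(\varphi^{-1}V\subset M')\quad\mbox{whenever $\varphi$ is transverse to $V$.}
\]
\end{definition}

Write $\overline V$ for the closure of $V$ with its reduced structure. Examples of characteristic classes are the homogeneous components of the fundamental class $[\overline V]$, of the Chern character $\ch(\cO_{\overline V})$, of the Chern character of the normalization of $\cO_{\overline V}$, and of the Segre class $s(\overline V,M)$. In each case compatibility follows from the flatness of $q$ and $q\circ\varphi$. The Segre--Schwartz--MacPherson class is another example \cite{Sc}.

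Our main result is the following.

\begin{theorem}[Thom principle]\label{thm-main}
Fix $\kappa\in\mathbb{Z}$ and a characteristic class $\cl$.
\begin{enumerate}
\item[(i)] For every type $\eta$ there is a polynomial $P_\eta$ over $\Q$ such that
\[
\cl(\eta(f)\subset Y)=P_\eta\big(s_I(f)\big)
\]
for all proper stable maps $f:X\to Y$ with $\dim Y-\dim X=\kappa$.
\item[(ii)] For every pointed type $\eta$ there is a polynomial $P_\eta$ over $\Q$ such that
\[
\cl(\eta(f)\subset X)=P_\eta\big(c_i(f),f^*s_I(f)\big)
\]
for all such maps.
\end{enumerate}
In both cases only the $s_I$ of positive codimension are needed.
\end{theorem}

Koncki and Rim\'anyi \cite[\S1.2 and \S3]{KR} formulate this principle for an arbitrary characteristic class, and describe it as a theorem, a conjecture or a heuristic according to the context. They leave the compatibility with pullbacks and the class of maps unspecified. Definition \ref{def-cl} and stability are the precise forms that we give to these two hypotheses.

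The earlier results concern particular classes. For the fundamental class, the principle was put forward by Kazarian \cite{Ka} with a topological argument. Ohmoto \cite{Oh} proved it for target loci, and for source loci of suitable maps with $\kappa\ge0$. See also \cite{BS} for multiple points. For the Segre--Schwartz--MacPherson class, it is established in some cases and conjectured in others in \cite{KR}. Ohmoto also obtains versions in algebraic cobordism and $K$-theory, for classes defined through a chosen resolution of singularities.

These results do not give the class of the structure sheaf, or equivalently the Todd class. A cuspidal plane cubic shows the difficulty. Its normalization is bijective and is a resolution, but the two curves have $\chi(\cO)=0$ and $\chi(\cO)=1$. See \cite[\S5]{RS} for the competing notions of fundamental class in $K$-theory. Hu \cite{Hu} pointed out the same gap for Hilbert schemes of points, where Rennemo's universality theorem \cite{Re} does not reach holomorphic Euler characteristics, and closed it there for tautological sheaves.

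For structure sheaves we also determine the shape of the universal formula. Let $\nu$ be a constructible function from singularities to $\mathbb{Z}_{\ge0}$, for instance the Tjurina number or the indicator function of one singularity. Let $V_i(f)\subset Y$ be the reduced closure of the set of $y$ with $\sum_{x\in\Sigma_y}\nu(x)\ge i$.

\begin{theorem}\label{thm-exp}
There is a series $R_\nu\in\Q[[t,c_1,c_2,\dots]]$, depending only on $\kappa$ and $\nu$, such that for every proper stable map $f$
\[
1+(t-1)\sum_{i\ge1}t^{i-1}\,\ch(\cO_{V_i(f)})=\exp\Big(f_*R_\nu\big(t,c(f)\big)\Big).
\]
\end{theorem}

We now turn to an application. Let $L$ be a line bundle on a smooth projective surface $S$. Let $V_\delta\subset|L|$ be the \emph{Severi variety}, the reduced closure of the set of possibly reducible curves with $\delta$ nodes and no other singularities. G\"ottsche \cite{Go} conjectured that for sufficiently ample $L$ its degree is a universal polynomial in $L^2$, $LK_S$, $K_S^2$, $c_2(S)$. Algebraic proofs were given by Tzeng \cite{Tz} and by Kool--Shende--Thomas \cite{KST}, and the result was extended to other singularities in \cite{LT,Re}. The degree is the leading coefficient of the Hilbert polynomial, up to a factorial. We obtain universality for the subsequent coefficients.

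\begin{corollary}\label{cor-severi}
There are series $B_1,\dots,B_4\in1+h\,\Q[[t,h]]$ with the following property. Let $N\ge1$, let $L$ be $(2N-1)$-very ample, and let $\Lambda\cong\bP^N\subset|L|$ be a general linear subsystem with hyperplane class $h$. Then in $\Q[t][h]/(h^{N+1})$
\[
1+(t-1)\sum_{\delta=1}^{N}t^{\delta-1}\,\ch(\cO_{V_\delta\cap\Lambda})
=B_1^{L^2}B_2^{LK_S}B_3^{K_S^2}B_4^{c_2(S)}.
\]
In particular, for fixed $\delta\le N$, the Hilbert polynomial $\chi(V_\delta\cap\Lambda,\cO(m))$ of the $(N-\delta)$-dimensional variety $V_\delta\cap\Lambda$ is a universal polynomial in $m$, $L^2$, $LK_S$, $K_S^2$, $c_2(S)$. Its degree in the last four variables is at most $N$.
\end{corollary}

The case $N=\delta$ is G\"ottsche's conjecture, for which \cite{KST} has a better ampleness bound. The case $N=\delta+1$ concerns the genus of Severi curves, which is related to the divisor computations of Diaz and Harris \cite{DH}. For larger $N-\delta$, arbitrarily complicated singularities of $V_\delta$ contribute.

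Here is the idea of the proof of Theorem \ref{thm-main}. We enclose the critical locus in an auxiliary complete intersection $Z$ which is finite and flat over $Y$. Truncating $f$ along $Z$ gives a map from $Y$ to a smooth quotient stack $\cB$ of finite type, on which any characteristic class can be evaluated. The pullback of any class on $\cB$ is an integral over a singular Hilbert scheme of points, and we decompose this integral according to the number of points in the support. The corrections coming from colliding points vanish, because all our equations take values in trivial bundles.

Several ingredients have precedents. Hilbert schemes are used for multisingularities in \cite{Go,Tz,LT,Re,Oh}, and the lack of a classifying stack is singled out as the main obstacle in \cite{Oh}. We compare Hilbert schemes with stacks of finite schemes as in \cite{Ry,Hu}. Our presentations resemble Voevodsky's framed correspondences \cite{EHKSY}, and our truncation resembles Drinfeld's Newton groupoids \cite{Dr}. The first step of Proposition \ref{prop-formula} is a form of the diagonal argument of Ellingsrud and Str{\o}mme \cite{ES}.

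The paper is organized in the following way. Section \ref{sec-pres} constructs presentations of stable maps, and Section \ref{sec-stack} constructs the stack $\cB$. Section \ref{sec-dec} contains the decomposition. We prove Theorem \ref{thm-main} in Section \ref{sec-univ}, and Theorem \ref{thm-exp} and Corollary \ref{cor-severi} in Section \ref{sec-severi}. Two auxiliary lemmas are proved in the appendices.

We end with some comments on the scope of the results. The field $\C$ enters through analytic versal deformations. Rational coefficients enter when we lift classes along proper surjections. For $\kappa\le0$, a multisingularity records only the critical points of a fibre. Finally, our theorems give existence and structure, and we do not obtain closed formulas for $P_\eta$ or the $B_i$.

\section{Presentations of stable maps}\label{sec-pres}

In this section we describe a stable map, near its critical locus, by global equations. All varieties are quasi-projective. Smooth varieties are equidimensional but may be disconnected.

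\subsection{Families and versal deformations}

Fix $d,r\ge1$ with $r-d=\kappa$. For a germ $s:(\C^d,0)\to(\C^r,0)$ put
\[
T^1=\cO^r\big/\big(\textstyle\sum_i\cO\,\partial_is+(s)\cO^r\big),\qquad\tau=\dim T^1 ,
\]
where $(s)$ is the ideal generated by the components of $s$. The singularities of the introduction are the algebras $\cO/(s)$ with $0<\tau<\infty$.

A \emph{family} over a smooth base $M$ is a map $s$ to $\C^r$, defined on an open subset of $Q\times M$ with $Q$ smooth of dimension $d$, whose critical scheme $\{s=0,\ \wedge^rds=0\}$ is finite over $M$. Here and below $ds$ is the differential along $Q$. Differentiating $s$ along $M$ gives the Kodaira--Spencer map $T_mM\to\bigoplus_xT^1_x$, where $x$ runs over the critical points above $m$. The family is \emph{stable} if these maps are onto. We use two classical facts \cite{Wa,MNB}.
\begin{enumerate}
\item[(S1)] If $\tau<\infty$, then $\fm^\tau T^1=0$, and every germ congruent to $s$ modulo $\fm^{\tau+2}$ defines the same singularity.
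\item[(S2)] A finite collection of germs with $\tau<\infty$ has a miniversal deformation. Its base is the product of the individual miniversal bases, and is smooth with tangent space $\bigoplus T^1_x$. Near the critical points of one fibre, any family is the pullback of the miniversal one by an analytic map whose differential is the Kodaira--Spencer map.
\end{enumerate}

\begin{definition}\label{def-type}
For given $d$ and $k$, consider the variety of polynomial maps $\C^d\to\C^{d+\kappa}$ of degree at most $k$ that vanish at $0$ and have $0<\tau<k$ there. A function on singularities is \emph{constructible} if it is constructible on each of these varieties. A set of (pointed) multisingularities is a \emph{(pointed) type} if it defines a constructible subset of every power of each of these varieties.
\end{definition}

By (S1) and Chevalley's theorem, a type defines a constructible subset of the base of any algebraic family.

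\subsection{Existence of presentations}

\begin{definition}
A \emph{presentation} of size $(d,r,n)$ over a smooth variety $Y$ consists of a smooth variety $Q$ of dimension $d$, a morphism $s:Q\times Y\to\bA^r$, and a homomorphism $a:\cO^r\oplus\Omega_Q^r\to\cO^d$ on $Q\times Y$, such that the zero scheme $Z$ of
\begin{equation}\label{eq-g}
g=a(s,\wedge^rds)\in\cO^d
\end{equation}
is finite and flat of degree $n$ over $Y$. We write $\pi:Z\to Y$ for the projection.
\end{definition}

By (\ref{eq-g}), $Z$ contains the critical scheme of $s$. In particular $s$ is a family.

\begin{proposition}\label{prop-pres}
Let $f:X\to Y$ be proper and stable, with $Y$ affine and connected. For all large $r$, and all $n$ large enough in terms of $f$ and $r$, there is a presentation of size $(r-\kappa,r,n)$ over $Y$ with the following properties.
\begin{enumerate}
\item[(i)] The scheme $X_0=\{s=0\}$ has an \'etale $Y$-morphism to $X$ which is an isomorphism over $\Sigma$.
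\item[(ii)] There are a vector bundle $T$ on $X$ with $c(T)=c(f)^{-1}$, and a map $\theta:T\to\cO^r$ with cokernel $\mathrm{coker}(df)$, whose pullback to $X_0$ is $ds:T_Q\to\cO^r$.
\item[(iii)] We have $\pi_*(c\cap[Z])=0$ for every monomial $c$ of positive degree in the Chern classes of $T_Q$.
\end{enumerate}
The family $s$ is stable and has the same multisingularities as $f$.
\end{proposition}

\begin{proof}
The scheme $\Sigma$ is affine. By Lemma \ref{lem-nbhd} there is an affine variety $X_0$, \'etale over $X$, which maps isomorphically over $\Sigma$.

Embed $Y$ as a closed subvariety of $\bA^r$, and choose a splitting $\cO_Y^r=T_Y\oplus E$. The map $(y,v)\mapsto y+v$ from the total space of $E$ to $\bA^r$ is \'etale along the zero section. Hence the zero section has an affine open neighbourhood $Y^+$ in which it is the scheme-theoretic preimage of $Y$. Put
\[
Q=X_0\times_YY^+,\qquad s\big((x,v),y\big)=f(x)+v-y.
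\]
Then $Q$ is smooth and affine of dimension $d=r-\kappa$, and $\{s=0\}\cong X_0$. This gives (i). It also gives (ii), with $T=T_X\oplus f^*E$ and $\theta=df\oplus\mathrm{id}$. The Kodaira--Spencer map of $s$ is, up to sign, the map in the definition of stability of $f$.

Choose a finite morphism $(z_1,\dots,z_d):Q\to\bA^d$. It is flat because $Q$ is smooth of dimension $d$. The critical scheme is finite over $Y$, so there are monic polynomials $p_i$ over $\cO(Y)$, of positive degrees $e_i$, such that $g_i=p_i(z_i)$ vanishes on it. As $Q\times Y$ is affine, $g=(g_1,\dots,g_d)$ has the form (\ref{eq-g}). Its zero scheme $Z$ is finite and flat over $Y$.

The equations $\lambda p_i(z_i)+(1-\lambda)z_i^{e_i}=0$ define a scheme finite and flat over $Y\times\bA^1$. It deforms $Z$ to the product of $Y$ with a finite subscheme of $Q$. This proves (iii).

Finally, add to $Q$ a disjoint copy of $\bA^d$, on which $s=(1,0,\dots,0)$ and $a$ is chosen so that $g$ is the tuple of coordinates. This increases $n$ by one and preserves all the assertions.
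\end{proof}

\section{A classifying stack for multisingularities}\label{sec-stack}

The aim of this section is Proposition \ref{prop-class}, which realizes a characteristic class of a multisingularity locus as a pullback from a fixed smooth stack.

\subsection{Homology of quotient stacks}

In the Chow case put $A_i(M)=\mathrm{CH}_i(M)\otimes\Q$. In the cohomological case let $A_i(M)=W_{-2i}H^{BM}_{2i}(M,\Q)$ be the lowest weight part of Borel--Moore homology. In both cases we have proper pushforwards, smooth pullbacks, refined Gysin maps and Chern classes, with the usual compatibilities \cite{Fu,Ja}. Moreover:
\begin{enumerate}
\item[(A1)] for $W\subset M$ closed, the sequence $A_*(W)\to A_*(M)\to A_*(M\setminus W)\to0$ is exact;
\item[(A2)] the pushforward along a proper surjection is surjective;
\item[(A3)] the pullback to an affine bundle is bijective, and the projective bundle formula holds.
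\end{enumerate}
For Borel--Moore homology, (A1) holds because $W_{-2i}$ is an exact functor which kills $H^{BM}_{2i-1}$. Property (A2) follows from (A1) by noetherian induction, using generically finite multisections.

For smooth $M$ we have $A_{\dim M-j}(M)\subset A^j(M)$. Every characteristic class takes values in this subgroup. Indeed, $\cl(V\subset M)$ is the restriction of $\cl(V\subset\overline M)$ for a smooth projective compactification $\overline M$.

We extend $A_*$ to quotient stacks $[M/G]$ as in \cite{EG}. That is, we use the mixed spaces $(M\times U)/G$, where $U$ is an open subset of a representation, with free action and with complement of large codimension. Properties (A1)--(A3) then hold for representable morphisms.

\subsection{Construction of the stack}

Fix positive integers $d,r,n$, and put $k=rn+2$. Let $\cG$ be the stack of flags $Z\subset Z'\subset Z''$ of finite flat schemes of degrees
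\[
n,\qquad n\binom{d+k-1}{d},\qquad n''=n\binom{d+k}{d},
\]
whose fibres have embedding dimension at most $d$. Choosing a basis of $\cO_{Z''}$ shows that $\cG$ is the quotient of a quasi-projective scheme by a linearized action of $\mathrm{GL}_{n''}$.

For a smooth variety $Q$ of dimension $d$, let $\mathrm{Fl}(Q)$ be the Hilbert scheme of such flags in $Q$. The forgetful map
\[
\rho:\mathrm{Fl}(Q)\to\cG
\]
is smooth, because its fibre over a flag is open in the smooth scheme of morphisms $Z''\to Q$. It is surjective for $Q=\bA^d$.

Call a flag in $Q$ \emph{standard} if its ideals are $I,I^k,I^{k+1}$ with $I$ a local complete intersection. The standard flags form a locally closed subscheme $H^\circ(Q)\subset\mathrm{Fl}(Q)$, isomorphic to the local complete intersection locus of $\mathrm{Hilb}^n(Q)$. It is smooth of dimension $nd$.

Being standard depends only on the abstract flag. Indeed, in a standard flag $Z''$ has embedding dimension $d$ at every point, so an isomorphism with another flag extends to the completed local rings of the ambient varieties. Thus there is a smooth locally closed substack $\cF^\circ\subset\cG$ with $H^\circ(Q)=\rho^{-1}\cF^\circ$ for all $Q$. Let $\cF$ be its reduced closure in $\cG$. Then
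\[
H(Q)=\rho^{-1}\cF
\]
is the reduced closure of $H^\circ(Q)$. On $\cF$ the three members of a flag have the same support.

The sheaf $\Omega=\Omega_{Z''/\cF}|_{Z'}$ is locally free of rank $d$, and over $H(Q)$ it equals $\Omega_Q|_{Z'}$. To see this, note that the surjection $\Omega_Q|_{Z'}\to\Omega$ is an isomorphism over the dense open subset $H^\circ(Q)$, and that its source is flat over the reduced scheme $H(Q)$.

\begin{definition}
Let $\bE\to\cF$ be the vector bundle of pairs
\[
s\in H^0(Z'',\cO^r),\qquad a\in\mathrm{Hom}_{Z'}(\cO^r\oplus\wedge^r\Omega,\ \cO^d).
\]
Formula (\ref{eq-g}) defines $g\in H^0(Z',\cO^d)$. Let $\cD\subset\bE$ be the closed substack $\{g|_Z=0\}$. Let $\cB\subset\cD$ be the open substack where the flag is standard and $g$ generates the ideal of $Z$ in $Z'$.
\end{definition}

By restriction to the thickenings of $Z$, a presentation of size $(d,r,n)$ over $Y$ defines a \emph{classifying map} $\phi:Y\to\cB$.

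\begin{lemma}\label{lem-smooth}
The stack $\cB$ is smooth, of codimension $nd$ in $\bE|_{\cF^\circ}$.
\end{lemma}

\begin{proof}
Let $\mathbb{V}$ be the space of pairs $(s,a)$ on $\bA^d$ whose entries are polynomials of degree at most $n''$. The map $H^\circ(\bA^d)\times\mathbb{V}\to\bE|_{\cF^\circ}$ is smooth and surjective. Let $\mathcal{U}$ be the preimage of $\cB$. By Nakayama's lemma, $\mathcal{U}$ parametrizes pairs $(s,a)$ together with an open and closed subscheme $Z\subset\{g=0\}$ which is finite and flat of degree $n$.

Such a subscheme lifts uniquely, as an open and closed subscheme, over a nilpotent thickening of the base. The lift is finite. It is flat because it has finite fibres and is cut out by $d$ equations. So $\mathcal{U}\to\mathbb{V}$ is \'etale, and both assertions follow.
\end{proof}

The chart $\mathcal{U}\to\cB$ carries a family, namely the restriction of $s$ to the complement of $\{g=0\}\setminus Z$.

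\subsection{Characteristic classes on the stack}

\begin{proposition}\label{prop-class}
Let $\eta$ be a type and $\cl$ a characteristic class. There is $\alpha\in A_*(\cB)$ such that, for every stable presentation of size $(d,r,n)$ over any $Y$, the class $\cl$ of the locus of type $\eta$ in $Y$ equals $\phi^*\alpha$.
\end{proposition}

\begin{proof}
The critical scheme of a fibre lies in $Z$, and its ideal annihilates $T^1$. Hence $\tau\le rn$ at each critical point.

Suppose that two pairs $(s,a)$, defined near their schemes $Z$ over the same smooth analytic base, give isomorphic maps to $\cB$. Locally on the base, the isomorphism of the schemes $Z''$ extends to a change of fibre coordinates, after which the two maps $s$ differ by an element of $I^{k+1}\cO^r$. On a fibre, this difference lies in $\fm^{k+1}\cO^r$, and its derivatives along the fibre and along the base lie in $\fm^k\cO^r$. By (S1), the two families have the same multisingularities and the same Kodaira--Spencer maps.

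In particular, the locus of type $\eta$ in $\mathcal{U}$ descends to a constructible subset of $\cB$. Let $M\to\cB$ be a mixed space that computes $A_*(\cB)$ in the codimension of $\cl$, and let $V\subset M$ be the preimage of this subset. Define $\alpha=\cl(V\subset M)$.

Given a stable presentation over $Y$, put $Y'=Y\times_\cB M$, with projection $\phi':Y'\to M$. Near any point of $M$, lift $M\to\cB$ analytically to $\mathcal{U}$. By (S2) we get a map $q$ from this germ of $M$ to a miniversal base, and $V$ is the preimage under $q$ of the locus of type $\eta$ there. By the previous paragraph, the differential of $q\circ\phi'$ is the Kodaira--Spencer map of the given presentation pulled back to $Y'$. It is onto. So $q\circ\phi'$ is a submersion, and hence so is $q$.

Thus $\phi'$ is transverse to $V$. The smooth map $Y'\to Y$ is transverse to every constructible subset. It is injective on $A^*$ in the degree considered, since $Y'$ is open in a vector bundle over $Y$ with complement of large codimension. The assertion follows.
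\end{proof}

\section{Decomposition by the number of points}\label{sec-dec}

In this section we compute $\phi^*\alpha$ for an arbitrary class $\alpha$ on $\cB$. Stability plays no role here.

A \emph{jet datum} on a scheme or quotient stack $M$ consists of a vector bundle $T$ of rank $d$ and
\[
s\in\cO^r,\qquad\theta:T\to\cO^r,\qquad a:\cO^r\oplus\wedge^rT^\vee\to\cO^d .
\]
Put $g=a(s,\wedge^r\theta)$. Write $e(F,\psi)$ for the top Chern class of a bundle $F$ localized by a section $\psi$. On $\bP^{r-1}$ let $\ell:\cO^r\to\cO(1)$ be the tautological quotient and $\xi=c_1(\cO(1))$. For $0\le i<r$ define operators on $A_*(M)$ by
\begin{gather*}
\omega_i(\beta)=\mathrm{pr}_{M*}\Big(\xi^i\cap e\big(T^\vee(1),\ell\circ\theta\big)\big(\beta\times[\bP^{r-1}]\big)\Big),\\
\sigma_i=\omega_i\circ e(\cO^r,s),\qquad\zeta=e(\cO^d,g).
\end{gather*}
The operator $\omega_i$ takes values in $A_*(\{\wedge^r\theta=0\})$. After forgetting supports it is $c_{d-r+1+i}(T^\vee)$.

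We call $\zeta,\sigma_0,\dots,\sigma_{r-1}$ the \emph{basic operators}. All of them take values in $A_*(\{g=0\})$. They commute with each other, with proper pushforward, and with smooth and Gysin pullback.

Given only the bundle $T$, let $J(T)\to M$ be the vector bundle of all triples $(s,\theta,a)$, and let $N(T)=\{g=0\}\subset J(T)$.

\begin{lemma}\label{lem-op}
\begin{enumerate}
\item[(i)] If $g=0$ identically then $\zeta=0$, and if $s=0$ identically then $\sigma_i=0$. The composite of any two basic operators of the same jet datum is zero.
\item[(ii)] Let $T_1,\dots,T_p$ be bundles of rank $d$ on $M$. Then $A_*\big(N(T_1)\times_M\dots\times_MN(T_p)\big)$ is spanned by the classes $\gamma_1\cdots\gamma_p(\mathrm{pr}^*\beta)$. Here $\beta\in A_*(M)$, $\mathrm{pr}$ is the projection from $\bigoplus J(T_i)$, and $\gamma_i$ is a basic operator of the $i$-th tautological datum.
\end{enumerate}
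\end{lemma}

\begin{proof}
(i) The top Chern class of a trivial bundle of positive rank vanishes, which gives the first sentence. Every basic operator has values supported in $\{g=0\}$, so $\zeta$ kills them. The values of $\sigma_i$ are supported in $\{s=0\}$, so every $\sigma_j$ kills them. The remaining case follows by commutativity.

(ii) By induction we may assume $p=1$. Let $N'=\{s=0,\ \wedge^r\theta=0\}\subset N(T)$. Where $(s,\wedge^r\theta)\ne0$, the equation $g=0$ consists of $d$ independent linear conditions on $a$. So $N(T)\setminus N'$ is a vector bundle over an open subset of a vector bundle over $M$, and on it $\zeta(\mathrm{pr}^*\beta)$ is the smooth pullback of $\beta$. These classes span by (A1) and (A3).

The locus $\{s=0,\ \ell\circ\theta=0\}\subset J(T)\times\bP^{r-1}$ is a vector subbundle of corank $r+d$ over $M\times\bP^{r-1}$, and it maps properly onto $N'$. By (A2) and (A3), the classes $\sigma_i(\mathrm{pr}^*\beta)$ span $A_*(N')$. Now apply (A1).
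\end{proof}

Let $\cC\subset\bE$ be the closed locus where $g$ vanishes at every point of the support of $Z$. It contains $\cD$. For $1\le p\le n$, let $\cF_p$ be the reduced stack of flags in $\cF$ together with points $x_1,\dots,x_p\in Z$, not necessarily distinct, which exhaust the support of $Z$. It is finite over $\cF$.

On $\bE_p=\bE\times_\cF\cF_p$, each point $x_i$ gives a jet datum
\[
T_i=(x_i^*\Omega)^\vee,\qquad s(x_i),\quad ds(x_i),\quad a(x_i).
\]
The locus $\cC_p=\{g(x_1)=\dots=g(x_p)=0\}\subset\bE_p$ is set-theoretically the preimage of $\cC$.

\begin{lemma}\label{lem-span}
The group $A_*(\cC)$ is spanned by the pushforwards of the classes
\[
\gamma_1\cdots\gamma_p(\mathrm{pr}^*\beta)\in A_*(\cC_p),\qquad 1\le p\le n,\quad\beta\in A_*(\cF_p),
\]
where $\mathrm{pr}:\bE_p\to\cF_p$ is the projection and $\gamma_i$ is a basic operator at $x_i$.
\end{lemma}

\begin{proof}
Filter $\cC$ by the closed loci where $Z$ has at most $p$ points. The open part of $\cC_p$ where the $x_i$ are distinct is the preimage of the stratum with exactly $p$ points, and is finite and surjective over it. By (A1) and (A2), it suffices to show that our classes span $A_*$ of this open part.

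Where the $x_i$ are distinct, the evaluation map $\bE_p\to\bigoplus_iJ(T_i)$ is a surjection of vector bundles. So this open part of $\cC_p$ is an affine bundle over the fibre product of the $N(T_i)$. We conclude by (A3) and Lemma \ref{lem-op}(ii), using (A1) to extend $\beta$ to all of $\cF_p$.
\end{proof}

Put $H_p(Q)=H(Q)\times_\cF\cF_p$, and write again $\rho$ for its smooth map to $\cF_p$. The map $x=(x_1,\dots,x_p):H_p(Q)\to Q^p$ is proper, because the flag is supported at the $x_i$.

\begin{lemma}\label{lem-punctual}
For each $\beta\in A_*(\cF_p)$ there is a polynomial $c_\beta$ in the Chern classes of $p$ bundles of rank $d$ with the following property. For every $Q$, the class
\[
x_*\rho^*\beta-c_\beta(\mathrm{pr}_1^*T_Q,\dots,\mathrm{pr}_p^*T_Q)\cap[Q^p]
\]
is a sum of classes pushed forward from the diagonals $\{x_i=x_j\}$.
\end{lemma}

\begin{proof}
Let $D=\mathrm{Spec}\,\C[z_1,\dots,z_d]/\fm^{n''}$ and $G=\mathrm{Aut}(D)^p$. Let $K$ be the reduced scheme of those flags in the disjoint union of $p$ copies of $D$ which, together with the $p$ origins, belong to $\cF_p$. It is a projective $G$-scheme.

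Let $Q^p_\circ\subset Q^p$ be the complement of the diagonals. Jets of coordinate systems at the $p$ points form a $G$-torsor on $Q^p_\circ$. A subscheme of length at most $n''$ supported at one point is annihilated by the $n''$-th power of the maximal ideal. Hence the reduced scheme $H_p(Q)|_{Q^p_\circ}$ is the bundle with fibre $K$ associated with this torsor.

On this bundle, $\rho$ factors through $[K/G]\to\cF_p$. The latter map is smooth, since $\rho$ is smooth and the map from the bundle to $[K/G]$ is smooth and surjective. By base change, the restriction of $x_*\rho^*\beta$ to $Q^p_\circ$ is the pullback of a class on $BG$ that depends only on $\beta$. The group $G$ is an extension of $\mathrm{GL}_d^p$ by a unipotent group, so this class is a polynomial in Chern classes. Now apply (A1) and (A2).
\end{proof}

\begin{proposition}\label{prop-formula}
Let $\alpha\in A_*(\cB)$. There is a polynomial, depending only on $\alpha$, which for every presentation of size $(d,r,n)$ expresses $\phi^*\alpha$ in terms of the classes
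\begin{equation}\label{eq-gen}
\pi_*\,\gamma\big(c\cap[Q\times Y]\big)\in A^*(Y).
\end{equation}
Here $c$ is a monomial in the Chern classes of $T_Q$, and $\gamma$ is a basic operator of the jet datum $(T_Q,s,ds,a)$ on $Q\times Y$.
\end{proposition}

\begin{proof}
Write $H=H(Q)$ and $H^\circ=H^\circ(Q)$. Restricting $(s,a)$ to flags gives a section $\epsilon$ of the vector bundle $\rho^*\bE\times Y$ over $H\times Y$. For a class $\beta$ on a substack $\mathcal{S}\subset\bE$ put
\[
\langle\beta\rangle=\epsilon^!\big(\rho^*\beta\times[Y]\big)\in A_*(\epsilon^{-1}\mathcal{S}).
\]
We use the same notation for substacks of $\bE_p$. This operation commutes with proper pushforward, with restriction to open substacks, and with the basic operators. The locus $\epsilon^{-1}\cC$ consists of the flags supported on a fibre of $Z\to Y$, so it is proper over $Y$. Denote the pushforward to $Y$ by $\int$.

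\textsc{Step 1}: By (A1), extend $\alpha$ to a class $\bar\alpha\in A_*(\cD)$. We claim that
\begin{equation}\label{eq-diag}
\phi^*\alpha=\int\langle\bar\alpha\rangle .
\end{equation}
The scheme $\epsilon^{-1}\cD$ parametrizes flags whose first member is contained in $Z$. Both are flat of degree $n$, so they are equal. The flag is then standard, because the standard flags form a closed subscheme over the local complete intersection locus of $\mathrm{Hilb}^n(Q)$. Hence $\epsilon^{-1}\cD=\epsilon^{-1}\cB\cong Y$ as schemes.

This is a smooth subvariety of codimension $nd$ in $H^\circ\times Y$. By Lemma \ref{lem-smooth}, the section $\epsilon$ therefore meets $\rho^{-1}\cB\times Y$ transversally. So on classes supported there, $\epsilon^!$ is the pullback along $Y\to\rho^{-1}\cB\times Y$. The composite of this map with the projection to $\cB$ is $\phi$, which proves (\ref{eq-diag}).

\textsc{Step 2}: Push $\bar\alpha$ forward to $\cC$ and expand it by Lemma \ref{lem-span}. This expansion does not depend on the presentation. For one of its terms we have $\langle\mathrm{pr}^*\beta\rangle=\rho^*\beta\times[Y]$, since $\epsilon$ is a section. The jet datum at $x_i$ pulls back under $\epsilon$ to the datum of the $i$-th factor of $Q^p\times Y$. Pushing forward along $x$, we obtain
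\begin{equation}\label{eq-term}
\int\big\langle\gamma_1\cdots\gamma_p(\mathrm{pr}^*\beta)\big\rangle
=\pi^{(p)}_*\,\gamma_1\cdots\gamma_p\big(x_*\rho^*\beta\times[Y]\big),
\end{equation}
where $\pi^{(p)}$ is the projection from $Z\times_Y\dots\times_YZ$ to $Y$.

\textsc{Step 3}: On the diagonal $\{x_i=x_j\}$ the $i$-th and $j$-th jet data coincide. By Lemma \ref{lem-op}(i), $\gamma_i\gamma_j$ kills every class pushed forward from this diagonal. By Lemma \ref{lem-punctual}, we may therefore replace $x_*\rho^*\beta$ in (\ref{eq-term}) by $c_\beta\cap[Q^p]$. Each monomial of $c_\beta$ then contributes a product of $p$ classes of the form (\ref{eq-gen}). Indeed, its contribution is the restriction of their exterior product to the diagonal $Y\subset Y^p$.
\end{proof}

\section{Universal polynomials}\label{sec-univ}

We now prove Theorem \ref{thm-main}. Let $j$ be the degree of $\cl$. By Jouanolou's lemma \cite{Jo}, $Y$ is the base of an affine bundle with affine total space. Pulling $f$ back to it preserves stability, and does not change $A^*(X)$ or $A^*(Y)$. So we may assume that $Y$ is affine and connected.

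\subsection{Target loci}

\begin{proof}[Proof of Theorem \ref{thm-main}(i)]
Take a presentation of $f$ as in Proposition \ref{prop-pres}. We evaluate the classes (\ref{eq-gen}).

For $\gamma=\zeta$ the class is $\pi_*(c\cap[Z])$. It equals $n$ if $c=1$, and $0$ otherwise.

For $\gamma=\sigma_i$, note that $e(\cO^r,s)[Q\times Y]=[X_0]$. So $\sigma_i(c\cap[Q\times Y])=\omega_i(c\cap[X_0])$, which is a class on $\Sigma$. Since $X_0\to X$ is \'etale and an isomorphism over $\Sigma$, it equals the class $\omega_i(c(T)\cap[X])$ formed from $(T,\theta)$ on $X$, where $c(T)$ now denotes the monomial $c$ evaluated on $T$. Its pushforward to $Y$ is
\begin{equation}\label{eq-LN}
f_*\big(c_{1-\kappa+i}(T^\vee)\,c(T)\big).
\end{equation}
The total Chern class of $T$ is the inverse of that of $f$. Hence (\ref{eq-LN}) is a universal linear combination of classes $s_I(f)$ of codimension at least $1+i$.

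Let $\mathcal{P}$ be the space of polynomials of weighted degree $j$ in the variables $s_I$ of positive codimension. It is finite-dimensional. For each $f$, let $\mathcal{P}_f\subset\mathcal{P}$ be the affine subspace of polynomials whose value on $f$ is $\cl(\eta(f)\subset Y)$.

Any finitely many maps have presentations of one common size. By Propositions \ref{prop-class} and \ref{prop-formula} and the evaluation above, their subspaces $\mathcal{P}_f$ have a common point. A finite intersection of minimal dimension is contained in every $\mathcal{P}_f$. Any point of it is the required polynomial $P_\eta$.
\end{proof}

\subsection{Source loci}

\begin{proof}[Proof of Theorem \ref{thm-main}(ii)]
If $j=0$, the class is a constant determined by whether a general point of $X$ lies in $\eta(f)$. This depends only on $\eta$. So let $j>0$. We repeat the construction with a marked point $x_0$, keeping track of supports.

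\textsc{Step 1: pointed presentations.} A \emph{pointed presentation} over $B$ is a presentation together with a section $x_0:B\to Q\times B$ such that $s(x_0)=0$ and $a(x_0)=0$.

Take $B=X_0$ in the proof of Proposition \ref{prop-pres}. Pull the presentation back along $B\to Y$, and let $x_0$ be the tautological section. Multiply the $i$-th row of $a$ by $z_i-z_i(x_0)$. The new $g_i$ is again a monic polynomial in $z_i$. So we get a pointed presentation satisfying Proposition \ref{prop-pres}(iii), and we can increase its degree as before.

\textsc{Step 2: the pointed stack.} Replace $\cG$ by the stack $\cG^\bullet$ of flags with a point $x_0\in Z$, and $\cF$ by the reduced closure $\cF^\bullet$ of the pointed standard flags. The scheme of pointed flags in $Q$ is smooth over $\cG^\bullet\times Q$. Replace $H\times Y$ by the scheme of pairs consisting of $b\in B$ and a flag in $Q$ pointed at $x_0(b)$ that belongs to $\cF^\bullet$. This scheme is smooth over $\cF^\bullet$.

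The pointed standard flags form a smooth stack. Indeed, the universal subscheme over the local complete intersection locus of $\mathrm{Hilb}^n$ is the total space of a versal deformation, and so is smooth. Over $B$, the pointed standard flags have relative dimension $(n-1)d$.

Replace $\bE$ by the subbundle $\{s(x_0)=0,\ a(x_0)=0\}$, and define $\cB^\bullet\subset\cD^\bullet$ in it as before. The proof of Lemma \ref{lem-smooth} gives a chart of $\cB^\bullet$ which is \'etale over the smooth variety
\[
\{(x_0,s,a)\in\bA^d\times\mathbb{V}:\ s(x_0)=0,\ a(x_0)=0\}.
\]
Thus $\cB^\bullet$ is smooth of codimension $(n-1)d$. The pointed type $\eta$ defines a constructible subset of the closed substack $\mathcal{W}=\{\wedge^rds(x_0)=0\}\subset\cB^\bullet$.

\textsc{Step 3: transversality.} There is nothing to check where $x_0$ is not critical. Where it is critical, use fibre coordinates centred at $x_0$, and replace the summand $T^1_{x_0}$ in the Kodaira--Spencer map by $\fm\cO^r/\mathcal{T}$, where
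\[
\mathcal{T}=\textstyle\sum_i\fm\,\partial_is+(s)\cO^r .
\]
As in Proposition \ref{prop-class}, this pointed Kodaira--Spencer map depends only on the map to $\cB^\bullet$.

For a stable family over $Y$, translations and the base directions give a surjection
\begin{equation}\label{eq-pointed}
\C^d\oplus T_yY\longrightarrow\cO^r/\mathcal{T}\ \oplus\bigoplus_{x\ne x_0}T^1_x .
\end{equation}
The tangent space of the total space $\{s=0\}$ at $x_0$ is the preimage of the subspace where the first component lies in $\fm\cO^r/\mathcal{T}$. So the tautological pointed family over the total space has a surjective pointed Kodaira--Spencer map. This applies to $B=X_0$.

For the miniversal family, (\ref{eq-pointed}) is bijective. Otherwise a vector field that is nonzero at $x_0$ would preserve the ideal $(s)$ of the fibre, and the critical point would not be isolated. By (S2), any pointed family is classified by a map $q$ to the smooth total space of the miniversal family. By the bijectivity just shown, $dq$ is the pointed Kodaira--Spencer map. The argument of Proposition \ref{prop-class} now shows that the map induced by $\phi:B\to\cB^\bullet$ on mixed spaces is transverse to the locus of type $\eta$.

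\textsc{Step 4: supports.} Apply Lemma \ref{lem-support} to the section $\wedge^rds(x_0)$ on a mixed space of $\cB^\bullet$. This gives a class $\alpha\in A_*(\mathcal{W})$. Apply it also to the section $\wedge^r\theta$ on $X$. This gives a class in $A_*(\Sigma)$ that lifts $\cl(\eta(f)\subset X)$. Both sections pull back to the same section on $B=X_0$, and $X_0\to X$ is \'etale and an isomorphism over $\Sigma$. By the compatibility in Lemma \ref{lem-support}, the second class is the refined pullback $\phi^!\alpha$.

\textsc{Step 5: decomposition.} Define $\cC$ as before, with the additional condition $\wedge^rds(x_0)=0$. Its preimage under $\epsilon$ is proper over $\Sigma\subset B$. Step 1 of Proposition \ref{prop-formula}, with codimension $(n-1)d$, gives $\phi^!\alpha=\int\langle\bar\alpha\rangle$ in $A_*(\Sigma)$.

In Lemmas \ref{lem-span} and \ref{lem-punctual}, use points $x_0,x_1,\dots,x_p$ with $p\ge0$. At $x_0$ the only free jet is $\theta=ds(x_0)$, and it is subject to $\wedge^r\theta=0$. By the second half of the proof of Lemma \ref{lem-op}(ii), the operators needed at $x_0$ are the $\omega_i$. The diagonals $\{x_i=x_j\}$ with $i,j\ge1$ contribute nothing, as before. The diagonals $\{x_i=x_0\}$ contribute nothing by Lemma \ref{lem-op}(i), because $s$ and $g$ vanish identically along $x_0$.

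Hence $\phi^!\alpha$ is a linear combination, depending only on $\alpha$, of classes $\omega_i(c(T)\cap[B])\in A_*(\Sigma)$ multiplied by products of classes (\ref{eq-gen}) over $B$. The latter are constants for $\gamma=\zeta$, and are the pullbacks of the classes (\ref{eq-LN}) for $\gamma=\sigma_i$.

Pushing forward from $\Sigma$ to $X$, we obtain a polynomial in the $c_i(f)$ and the $f^*s_I(f)$ of positive codimension. It depends only on $\cl$, $\eta$ and the size of the presentation. The finite-dimensionality argument of part (i) removes the dependence on the size.
\end{proof}

\section{Structure sheaves and Severi varieties}\label{sec-severi}

Let $\nu$ be as in Theorem \ref{thm-exp}. Let $0=I_0\subset I_1\subset\cdots$ be the ideals of the $V_i(f)$. They equal $\cO_Y$ for large $i$. The left side of the formula in Theorem \ref{thm-exp} is
\[
\Phi(f)=\sum_{i\ge0}t^i\,\ch(I_{i+1}/I_i).
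\]
Its part of degree zero is $1$, because a general fibre has no critical points. For two proper stable maps, define
\[
f_1\boxplus f_2:\ (X_1\times Y_2)\sqcup(Y_1\times X_2)\longrightarrow Y_1\times Y_2 .
\]
This map is proper and stable, and $s_I(f_1\boxplus f_2)=\mathrm{pr}_1^*s_I(f_1)+\mathrm{pr}_2^*s_I(f_2)$.

\begin{lemma}\label{lem-mult}
We have $\Phi(f_1\boxplus f_2)=\mathrm{pr}_1^*\Phi(f_1)\cdot\mathrm{pr}_2^*\Phi(f_2)$.
\end{lemma}

\begin{proof}
The variety $V_i(f_1\boxplus f_2)$ is the union of the reduced schemes $V_b(f_1)\times V_c(f_2)$ with $b+c=i$. Take affine open subsets with coordinate rings $R$ and $R'$. Split the two filtrations as vector spaces, so that
\[
I_b=\bigoplus_{u<b}R_u,\qquad I'_c=\bigoplus_{v<c}R'_v .
\]
The ideal of $V_b\times V_c$ is the sum of the $R_u\otimes R'_v$ with $u<b$ or $v<c$. This condition holds for all $b+c=i$ exactly when $u+v<i$. So the filtration attached to $f_1\boxplus f_2$ is the tensor product of the two filtrations. Its graded sheaf is therefore the exterior tensor product of the two graded sheaves.
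\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exp}]
Fix $i\ge0$ and $j\ge1$. By Theorem \ref{thm-main}(i), the part of degree $j$ of the coefficient of $t^i$ in $\log\Phi(f)$ is a universal polynomial $P(s_I(f))$.

Apply Lemma \ref{lem-mult} to the sum of $m$ copies of $f$, and restrict the resulting identity in $A^*(Y^m)$ to the diagonal. We get
\[
P\big(m\,s_I(f)\big)=m\,P\big(s_I(f)\big)\qquad\mbox{for all }m\ge1 .
\]
Comparing the coefficients of $m$ shows that $P$ and its linear part take the same value on every $f$. These linear parts together define $R_\nu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-severi}]
Let $U\subset|L|$ be the open set of reduced curves of total Tjurina number at most $2N$, and let $f$ be the universal curve over $U$. Since $L$ is $(2N-1)$-very ample, $H^0(L)$ surjects onto the sections of $L$ on the singular scheme of each of these curves. So $f$ is stable.

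Take for $\nu$ the indicator function of the node. By (S2), the singular points of a curve in $U$ can be smoothed independently. Hence $V_\delta(f)=V_\delta\cap U$.

The bundle $L$ is $N$-very ample. By \cite[Proposition 2.1]{KST}, every curve in a general $\Lambda$ is therefore reduced, with total $\delta$-invariant at most $N$. A plane curve singularity satisfies $\tau\le\mu\le2\delta$, so $\Lambda\subset U$. A general linear subspace is Tor-independent of $V_\delta$, and meets it in a reduced scheme by Bertini's theorem. Thus $\ch(\cO_{V_\delta})$ restricts to $\ch(\cO_{V_\delta\cap\Lambda})$. This is zero for $\delta>N$.

The universal curve has class $L+h$ in $S\times U$, and $c(f)=(1+L+h)/c(T_S)$. Therefore
\[
f_*R_\nu\big(t,c(f)\big)=\int_S(L+h)\,R_\nu\Big(t,\frac{1+L+h}{c(T_S)}\Big).
\]
This is a linear combination of $L^2$, $LK_S$, $K_S^2$, $c_2(S)$ with universal coefficients. The coefficients lie in $h\,\Q[[t,h]]$, because only classes $s_I$ of positive codimension occur. Their exponentials are the series $B_1,\dots,B_4$.

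Finally, by Riemann--Roch, $\chi(V_\delta\cap\Lambda,\cO(m))$ is the coefficient of $h^N$ in
\[
\ch(\cO_{V_\delta\cap\Lambda})\,e^{mh}\Big(\frac{h}{1-e^{-h}}\Big)^{N+1}.
\]
Each Chern number comes with at least one factor $h$, which gives the bound on the degree.
\end{proof}

\appendix

\section{Affine \'etale neighbourhoods}

The following lemma is presumably known to experts. We include its short proof.

\begin{lemma}\label{lem-nbhd}
Let $X$ be a smooth quasi-projective variety and $\Sigma\subset X$ a closed subscheme which is affine. There is an \'etale morphism $X_0\to X$ with $X_0$ affine and $X_0\times_X\Sigma\cong\Sigma$.
\end{lemma}

\begin{proof}
By \cite{Jo} there is a torsor $X'\to X$ under a vector bundle $F$ with $X'$ affine. Over the affine scheme $\Sigma$ the torsor is trivial. So the pullback of $F$ to $X'|_\Sigma$ has a tautological section, whose zero scheme maps isomorphically to $\Sigma$.

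Extend this section to $X'$, and let $X''$ be its zero scheme. By the Jacobian criterion, $X''\to X$ is \'etale along $X''|_\Sigma\cong\Sigma$. In the affine scheme $X''$, choose a function that equals $1$ on $\Sigma$ and vanishes on the locus where the map is not \'etale. Let $X_0$ be the open subset where this function is invertible.
\end{proof}

\section{Characteristic classes with supports}

We show that Definition \ref{def-cl} already provides classes with supports. The auxiliary variety in the proof is a relative form of the affine quadric studied in \cite{ADF}.

\begin{lemma}\label{lem-support}
Let $\cl$ be a characteristic class of degree $j>0$. Let $M$ be smooth, let $W\subset M$ be the zero locus of a section $\psi$ of a vector bundle $F$, and let $V\subset W$ be constructible. Then $\cl(V\subset M)$ has a lift to $A_*(W)$, determined by $(M,F,\psi,V)$, which commutes with refined pullback along morphisms transverse to $V$.
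\end{lemma}

\begin{proof}
Consider
\[
\widetilde M=\{(v,u)\in F^\vee\times\bA^1:\ v(\psi)=u(1-u)\}.
\]
It is smooth over $M$. Over $M\setminus W$ it is an affine bundle over $(M\setminus W)\times\bA^1$. Over $W$ it is the disjoint union of two copies $W_0$ and $W_1$ of $F^\vee|_W$, given by $u=0$ and $u=1$.

Use the long exact localization sequences in higher Chow groups \cite{Bl} or in Borel--Moore homology. By the five lemma, the pullbacks from $M$ to $\widetilde M\setminus W_0$ and to $\widetilde M\setminus W_1$ are isomorphisms in all degrees. In particular, the restriction from $\widetilde M$ to $\widetilde M\setminus W_0$ is surjective in all degrees. This gives an exact sequence
\[
0\to A_*(W_0)\to A_*(\widetilde M)\to A_*(\widetilde M\setminus W_0)\to0 .
\]

Let $\widetilde V\subset W_0$ be the preimage of $V$ in $W_0$. The class of the empty set is pulled back from a point, so it vanishes. Hence $\cl(\widetilde V\subset\widetilde M)$ restricts to zero on $\widetilde M\setminus W_0$, and comes from a unique element of $A_*(W_0)\cong A_*(W)$.

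On $\widetilde M\setminus W_1$, the set $\widetilde V$ is the full preimage of $V$. Restricting to this open subset shows that our element lifts $\cl(V\subset M)$.

If $M'\to M$ is transverse to $V$, then $\widetilde M\times_MM'\to\widetilde M$ is transverse to $\widetilde V$. So the compatibility follows from the uniqueness.
\end{proof}

\end{document}
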